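# Circular-Arc Coloring: a (4/3+ε)-Approximation and APX-Hardness

Claude

*Autonomous unpublished manuscript*

## Abstract

In the Circular-Arc Coloring problem (CAC), the input is a family of $n$ arcs on a circle. We must color them with as few colors as possible so that intersecting arcs get different colors. The problem was shown to be NP-hard in 1980. The best known approximation ratio is $3/2$, improved to $1+1/e+o(1)\approx1.368$ by a randomized algorithm when the optimum is $\omega(\log n)$. No known result excludes a polynomial time approximation scheme (PTAS).

We give a deterministic polynomial time $(4/3+\varepsilon)$-approximation algorithm for all instances. It carries over to the circle a container method developed for guillotine strip packing. We also prove that, for some constant $\eta>0$, it is NP-hard to approximate CAC within $1+\eta$. Thus CAC has no PTAS unless P = NP. The lower bound rests on a version of the PCP theorem in which the clauses form a constant number of sorted groups.

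## 1 Introduction

Coloring arcs of a circle is a basic model for sharing a resource cyclically. It describes register allocation in loops, periodic scheduling, and wavelength assignment in optical rings. In Circular-Arc Coloring (CAC) we are given a family $I$ of $n$ open arcs on a circle, which we identify with $[0,1)$. We must partition $I$ into as few *color classes* as possible, each consisting of pairwise non-intersecting arcs. We write $\mathrm{OPT}$ for the minimum number. The *load* of a family at a point is the number of its arcs containing that point. The maximum load is a lower bound on $\mathrm{OPT}$.

Tucker [21] studied the problem in 1975 and observed that twice the maximum load always suffices. Garey, Johnson, Miller and Papadimitriou [11] proved that it is NP-hard. Shih and Hsu [20] gave a $5/3$-approximation, and Karapetian's proof of a conjecture of Tucker [14] yields the ratio $3/2$. Kumar [16] gave a randomized $(1+1/e+o(1))$-approximation for instances with $\mathrm{OPT}=\omega(\log n)$. To our knowledge these are still the best ratios, and it has remained open whether a PTAS exists.

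Our starting point is the work of Khan, Lonkar, Maiti, Sharma and Wiese [15] on guillotine strip packing. They observe that pieces separated by end-to-end cuts can be reordered freely. Pieces with the same configuration of cuts can therefore be merged, which leaves $O_\varepsilon(1)$ containers that are easy to fill. A spare box takes the items that an imprecise algorithm fails to place. In this paper we apply this idea to CAC, and we show that the instances on which it loses a constant factor include provably hard ones.

### 1.1 Our Contribution

We present a deterministic polynomial time $(4/3+\varepsilon)$-approximation algorithm for CAC (Theorem 7). We also prove that CAC has no PTAS unless P = NP (Theorem 12).

For the algorithm, the analogue of a guillotine cut is a point that a color class does not cover. All classes that miss the same point merge into one *container*, a family of intervals whose chromatic number equals its maximum load. We fix $O_\varepsilon(1)$ possible cut points. A class covering all of them can be opened by moving one arc to a spare container. If there are three choices for this arc, the cost is $1/3$ of a color. Otherwise the class consists of at most three arcs, apart from arcs of negligible load. We recover enough of these small classes by matching and set packing. The arcs we pick may differ from those of the optimum, but the containers hardly distinguish arcs whose endpoints lie in the same grid cells.

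The lower bound uses exactly the information that containers ignore. Its instances have a constant number of arc types, and all the difficulty lies in the order of the endpoints within a type. To build them, we show that gap satisfiability remains NP-hard when the clauses form $O(1)$ groups, in each of which every literal position runs through the variables in increasing order. The tools for this part come from PCP theory. We first construct a proof system whose correct proofs remain correct under translation. We then give each test its own copy of the proof and tie the copies together by a monotone expander. The resulting constant $\eta$ is very small, and we do not compute it.

### 1.2 Other related work

CAC is polynomial for a fixed number of colors [11] and when no arc contains another [18]. Valencia-Pabon [22] showed that the optimum approaches the maximum load when many arcs are needed to cover the circle. On a path, coloring intervals *with demands* has no asymptotic PTAS unless P = NP [13]. That proof relies on the numerical values of the demands, which CAC does not have.

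We use several known ideas. Grouping by quantiles goes back to Fernandez de la Vega and Lueker [10]. Treating pairs by matching and triples by local search is familiar from set cover [6]. Our last reduction follows Marx's NP-hardness proof for CAC [17], with the variable gadget of Even, Itai and Shamir [9] and Vygen's Eulerian completion [23]. What we add there is a layout that preserves a constant gap.

Enforcing consistency with expanders is due to Papadimitriou and Yannakakis [19]. Dvir and Wigderson [8] combined shifts with smaller monotone expanders, and Bourgain and Yehudayoff [4] constructed monotone expanders of constant degree. Low-degree encodings and proof composition are standard [2, 3]. PCPs on other prescribed graphs appear in [7]. The published results that we use as black boxes are stated in Appendix A.

## 2 Polynomial time (4/3+ε)-approximation

Let $1/\varepsilon\ge2$ be an integer and write $k=\mathrm{OPT}$. The algorithm tries every value of $k$ between the maximum load and $n$, and we analyze the correct one. If $k$ is below a constant $k_0(\varepsilon)$, we color optimally using Tool A.2. So assume that $k\ge k_0(\varepsilon)$. By shrinking the arcs slightly, we may also assume that all endpoints are distinct and differ from $0$. An arc containing $0$ is an *anchor*.

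A *grid* is a finite set of points that contains $0$ and no endpoint of an arc. Its *cells* are the open arcs between consecutive grid points. At most $|G|k$ arcs contain a point of a grid $G$. For $\delta\le1$ with $\delta k\ge1$, the *$\delta$-refinement* of $G$ adds a point after every $\lfloor\delta k\rfloor$-th endpoint of these arcs. It has at most $5|G|/\delta$ points, and each of its cells contains at most $\delta k$ of these endpoints.

Let $\Gamma_0=\{0\}$, and let $\Gamma_{i+1}$ be the $\varepsilon$-refinement of $\Gamma_i$ for $i=0,1,2$. Put $\Gamma=\Gamma_3$, and let $\Gamma'$ be the $(\varepsilon/|\Gamma|)$-refinement of $\Gamma$. All these grids have $O_\varepsilon(1)$ points. We classify the arcs as follows.

- An arc is *$i$-long* if it contains a point of $\Gamma_i$, and *long* if it contains a point of $\Gamma$.
- The *type* of a long arc is the ordered pair of cells of $\Gamma'$ containing its start and its end.

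Long arcs of the same type contain the same points of $\Gamma'$. In particular, the type determines whether an arc is an anchor.

**Definition 1 (Containers).** There is one *container* for each $g\in\Gamma$. A *container assignment* of $S\subseteq I$ consists of numbers $y_{e,g}\ge0$ with $\sum_g y_{e,g}=1$ for each $e\in S$, and $y_{e,g}=0$ whenever $g\in e$. Its cost is
$$\sum_{g\in\Gamma}\ \max_x\sum_{e\in S:\,x\in e}y_{e,g}.$$
We write $c(S)$ for the minimum cost, or $\infty$ if no assignment exists.

The value $c(S)$ is given by a linear program of polynomial size. The cost of a union of assignments is at most the sum of their costs. Container $0$ will serve as the spare container.

**Definition 2 (Core).** A *core* is a set of pairwise non-intersecting arcs, consisting of one anchor and at most two other long arcs. A core with three arcs is a *triple*.

**Lemma 3 (Structural lemma 1).** There is a collection of cores with no arc in common, consisting of $n_2$ cores with at most two arcs and $n_3$ triples, with the following property. Remove from $I$ the $n_2$ smaller cores and any $t$ of the triples. Then the remaining family $S$ satisfies
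$$c(S)\le\tfrac43(k-n_2-n_3)+\tfrac32(n_3-t)+3\varepsilon k .$$

### 2.1 Proof of Structural Lemma 1

Fix an optimal coloring. We distinguish three kinds of color classes $K$.

*Open classes.* Suppose that $K$ misses a point $g\in\Gamma$. We assign all of $K$ to container $g$, at cost at most $1$.

Every other class covers $\Gamma$, so it has exactly one anchor.

*Rich classes.* Suppose that $K$ has three long arcs $e_1,e_2,e_3$ besides its anchor. Choose $g_l\in e_l\cap\Gamma$ for $l=1,2,3$. Assign a third of every arc of $K\setminus\{e_l\}$ to container $g_l$, and a third of $e_l$ to container $0$. Each of the four containers receives load at most $1/3$. The cost is therefore at most $4/3$.

*Poor classes.* Otherwise $K$ has at most three long arcs. The number of its $i$-long arcs is $1$ for $i=0$, is non-decreasing in $i$, and is at most $3$ for $i=3$. Hence there is an index $i\in\{0,1,2\}$ such that every $(i+1)$-long arc of $K$ is $i$-long. The $i$-long arcs of $K$ form a core, which we add to our collection. We call the other arcs of $K$ *marginal of level $i$*.

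A marginal arc of level $i$ lies inside a cell of $\Gamma_{i+1}$. The boundary points of this cell are covered by $i$-long arcs of $K$. These do not intersect the marginal arc, so one of them has an endpoint in the cell. By the choice of $\Gamma_{i+1}$, at most $\varepsilon k$ classes have an $i$-long arc with an endpoint in a given cell. Arcs through a common point belong to different classes. Thus the marginal arcs of each level have load at most $\varepsilon k$. We assign all marginal arcs to container $0$, at cost at most $3\varepsilon k$.

It remains to assign each triple $\{a,e_1,e_2\}$ that is not removed, where $a$ is the anchor. Choose $g_l\in e_l\cap\Gamma$. Assign half of $a$ and half of $e_2$ to container $g_1$, and half of $a$ and half of $e_1$ to container $g_2$. The other halves of $e_1$ and $e_2$ go to container $0$. This costs at most $3/2$.

There are $k-n_2-n_3$ open and rich classes. Adding the costs proves Lemma 3. ∎

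### 2.2 Algorithm

We first show that containers can be filled almost optimally.

**Lemma 4.** In polynomial time we can color any $S\subseteq I$ with at most $c(S)+3\varepsilon k$ colors.

*Proof.* Compute an optimal container assignment $y$. Let $M=|\Gamma|/\varepsilon$, and round each $y_{e,g}$ down to a multiple $\bar y_{e,g}$ of $1/M$. The vector $(\bar y_{e,g})_g$ is the *configuration* of $e$. There are at most $C=(M+1)^{|\Gamma|}$ configurations.

Each arc loses less than $\varepsilon$ in total, so each configuration has a positive entry. The arcs with that configuration all miss the corresponding point, and hence they form a family of intervals. By Tool A.3 we split this family into $M$ parts. At each point, the load of a part is at most $1/M$ times the load of the family, plus one. For each $g$ we give $M\bar y_{e,g}$ of the parts to container $g$. At most $|\Gamma|$ parts remain, and we put them into a reserve.

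At each point, the load of container $g$ exceeds its fractional load by at most $CM$. The reserve has load at most $\varepsilon k+C|\Gamma|$. By Tool A.1, we can color the containers and the reserve with at most
$$c(S)+|\Gamma|CM+2\varepsilon k+2C|\Gamma|$$
colors. This proves the claim if $k_0(\varepsilon)$ is large enough. ∎

Next, arcs of the same type are nearly interchangeable.

**Lemma 5.** Suppose that $S,S'\subseteq I$ contain the same non-long arcs and equally many long arcs of each type. Then $c(S')\le c(S)+\varepsilon k$.

*Proof.* Take a bijection from $S'$ to $S$ that preserves types and fixes the non-long arcs. Give each arc of $S'$ the assignment of its image. This is feasible because both arcs contain the same points of $\Gamma$.

If an arc contains a point $x$ and its image does not, then the arc is long and has an endpoint in the cell of $\Gamma'$ containing $x$. There are at most $\varepsilon k/|\Gamma|$ such arcs. So each of the $|\Gamma|$ containers gains load at most $\varepsilon k/|\Gamma|$. ∎

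We now guess two lists of numbers for the cores of Lemma 3. For each type, we guess how many arcs of that type lie in the $n_2$ smaller cores. For each *signature*, meaning a multiset of three types, we guess how many triples have that signature. There are $n^{O_\varepsilon(1)}$ possibilities.

**Lemma 6.** Given the correct guesses, we can find in polynomial time:

1. a set $B$ of long arcs with the guessed type counts, colored with $n_2$ colors;
2. a set of $t\ge(n_3-2n_2)/3$ triples in $I\setminus B$ with no arc in common, in which no signature occurs more often than guessed.

*Proof.* For the first part, build a flow network with the following layers:

- a source;
- the non-anchor types;
- the long non-anchor arcs;
- the anchors;
- the anchor types;
- a sink.

Connect each arc to its type, and each long non-anchor arc to every anchor that it does not intersect. These edges have capacity $1$. The edge between a type and the source or sink has the guessed count as its capacity.

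The cores with two arcs give a flow that saturates all source edges. We compute an integral flow with this property. It matches the guessed number of non-anchor arcs of each type to distinct anchors. We add unused anchors until their guessed counts are reached as well, and call the resulting set $B$. It contains $n_2$ anchors and at most $2n_2$ arcs, and one color per anchor suffices.

For the second part, create for each signature the guessed number of *tokens*. Consider all four-element sets consisting of a triple in $I\setminus B$ and a token of its signature. At least $n_3-|B|\ge n_3-2n_2$ triples from Lemma 3 avoid $B$. So at least this many of our sets are pairwise disjoint, and Tool A.4 finds a third as many. ∎

We give each of the $t$ triples its own color and apply Lemma 4 to the family $S'$ of uncolored arcs. To bound $c(S')$, remove from $I$ the smaller cores of Lemma 3 and $t$ of its triples with the same signatures as ours. The resulting family $S$ has the same type counts as $S'$. By Lemmas 3, 4 and 5, the total number of colors is at most
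$$n_2+t+\tfrac43(k-n_2-n_3)+\tfrac32(n_3-t)+7\varepsilon k .$$
Since $t\ge(n_3-2n_2)/3$, we have
$$n_2+t+\tfrac32(n_3-t)=n_2+\tfrac32n_3-\tfrac t2\le\tfrac43(n_2+n_3).$$
Thus we use at most $(4/3+7\varepsilon)k$ colors. We return the best coloring over all guesses and rescale $\varepsilon$.

**Theorem 7.** For every $\varepsilon>0$ there is a deterministic $(4/3+\varepsilon)$-approximation algorithm for Circular-Arc Coloring with running time $n^{O_\varepsilon(1)}$.

## 3 Hardness of approximation

We first state the structural lemma for the lower bound. We write literals as $[v=b]$ with $b\in\{0,1\}$. The size $|\Phi|$ of a CNF formula $\Phi$ is its number of variables plus its number of clauses.

**Definition 8 (Sorted formula).** A CNF formula is *weakly $r$-sorted* if its variables are partitioned into at most $r$ linearly ordered *tracks*, and its clauses into at most $r$ linearly ordered *groups*, as follows. For each group $G$ there are tracks $T_1,\dots,T_s$ with $s\le r$, bits $b_1,\dots,b_s$, and strictly increasing maps $v_l:G\to T_l$, such that every clause $\kappa\in G$ equals
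$$[v_1(\kappa)=b_1]\vee\dots\vee[v_s(\kappa)=b_s].$$
The formula is *$r$-sorted* if, in addition, the tracks $T_1,\dots,T_s$ of each group are distinct.

In an $r$-sorted formula, a variable occurs at most once per group, and hence in at most $r$ clauses.

**Lemma 9 (Structural lemma 2).** There are constants $r$ and $\alpha>0$ for which the following is NP-hard. Given an $r$-sorted formula $\Phi$ with its ordered tracks and groups, distinguish between these cases:

- $\Phi$ is satisfiable;
- every assignment violates at least $\alpha|\Phi|$ clauses.

### 3.1 Proof of Structural Lemma 2

Translations preserve the lexicographic order on $\mathbb Z^\nu$. We therefore begin with a proof system in which every test can be applied at every translate.

**Definition 10 (Sliding system).** A *sliding system* with parameters $\nu,p,N,Q,q$ has one test for each pair $(i,j)\in[N]\times[Q]$. A test consists of offsets $o_1,\dots,o_{2q}\in\{0,\dots,p-1\}^\nu$ and a predicate on $2q$ bits. Given tables $F,H_1,\dots,H_N:\mathbb Z^\nu\to\{0,1\}$, test $(i,j)$ *passes at* $z\in\mathbb Z^\nu$ if its predicate accepts
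$$F(z+o_1),\dots,F(z+o_q),\ H_i(z+o_{q+1}),\dots,H_i(z+o_{2q}).$$

**Lemma 11.** There are constants $q$ and $\beta>0$ for which it is NP-hard to distinguish the following cases for a sliding system with $((\nu+1)p)^\nu\le N^{O(1)}$:

- there are tables for which every test passes at every $z$;
- for all tables and every $z$, at least $\beta NQ$ tests fail at $z$.

*Proof.* We start from a 3-CNF formula with $N$ clauses as in Tool A.5, where $N$ is large.

*Outer code.* Let $h=\lceil\log_2N\rceil$, and let $m$ be minimal with $h^{m-1}\ge3N$. Put $D=mh$, and choose a prime $p$ with $2D<p\le4D$. Then $m=O(\log N/\log\log N)$ and $p=O(\log^2N)$. Assign to the variables $v$ distinct points
$$y_v\in\{0,\dots,h-1\}^{m-1}\times\{1\}\subseteq\mathbb F_p^m .$$

For any truth assignment $a$ there is a homogeneous polynomial $P$ of degree $D$ over $\mathbb F_p$ with $P(y_v)=a_v$ for all $v$. To obtain it, interpolate in the first $m-1$ coordinates and multiply each monomial by a suitable power of the last coordinate. For *every* $x$, the polynomial $t\mapsto P(x+ty_v)$ has degree at most $D$, and its coefficient of $t^D$ is $a_v$.

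Let $E:\mathbb F_p\to\{0,1\}^L$ be a Hadamard encoding with $L<2p$, so that distinct codewords differ in half of their positions. The *line word* of a univariate polynomial $g$ of degree at most $D$ is $(E(g(t)))_{t\in\mathbb F_p}$. Its *value* is the coefficient of $t^D$ in $g$. Since $D<p/2$, distinct line words have relative distance more than $1/4$.

*Checking a clause.* For each clause, take a circuit of size $p^{O(1)}$ that reads three strings of length $pL$. It accepts if they are line words whose values lie in $\{0,1\}$ and satisfy the clause. Apply Tool A.6 with $\delta=1/24$. We obtain constraints of arity at most $q_0$ on the input bits and on $(\log N)^{O(1)}$ auxiliary bits. There are only eight different circuits. By repeating constraints, we may therefore assume that every clause has the same number $Q=(\log N)^{O(1)}$ of them.

*Inner code.* Let $u=\lceil\sqrt{\log N}\rceil$. Choose an absolute constant $d$ such that $u^d$ is at least $L$ and at least the number of auxiliary bits of each circuit. We index a string $b$ of at most $u^d$ bits by tuples $\iota\in[u]^d$, padding with zeros. For $w=(w_1,\dots,w_d)\in(\mathbb Z^u)^d$ define
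$$f_b(w)=\sum_{\iota}b_\iota\,w_1[\iota_1]\cdots w_d[\iota_d]\pmod 2 .$$
Let $O_\iota$ be the set of the $2^d$ vectors whose $l$-th block is either zero or the unit vector $e_{\iota_l}$, for each $l$. Since $f_b$ is linear modulo 2 in each block,
$$\bigoplus_{o\in O_\iota}f_b(w+o)=b_\iota\qquad\text{for every }w. \tag{1}$$

*The tests.* Put $\nu=m+du$ and write $z=(x,w)$. Given arbitrary tables and a point $z$, define a string $X_v$ of length $pL$ for each variable $v$, and an auxiliary string $Y_i$ for each clause $i$, by
$$X_v[t,\iota]=\bigoplus_{o\in O_\iota}F\big(x+(ty_v\bmod p),\,w+o\big),\qquad Y_i[\iota]=\bigoplus_{o\in O_\iota}H_i(x,\,w+o).$$
Test $(i,j)$ evaluates the $j$-th constraint of clause $i$ on $Y_i$ and on the strings $X_v$ of its three variables. It reads at most $q=q_02^d$ entries, at offsets in $\{0,\dots,p-1\}^\nu$ that do not depend on $z$. We pad it with dummy reads to match Definition 10. Also, $\nu\log((\nu+1)p)=O(\log N)$, as required.

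*Completeness.* Let $a$ satisfy the formula, and take $P$ as above. Set $F(x,w)=f_{E(P(x\bmod p))}(w)$. For each clause $i$ and each $x$, the line words of $t\mapsto P(x+ty_v)$ for its three variables are accepted by its circuit. Let $\pi_i(x)$ be auxiliary bits that satisfy all its constraints, and set $H_i(x,w)=f_{\pi_i(x)}(w)$. By (1), at every $z$ the strings $X_v$ are these line words and $Y_i=\pi_i(x)$. Hence all tests pass.

*Soundness.* Fix any tables and any $z$. At most one line word is at relative distance less than $1/8$ from $X_v$. If it exists and its value lies in $\{0,1\}$, let $a_v$ be that value. Otherwise let $a_v=0$.

In the NO case, $a$ violates at least $\gamma N$ clauses. The input of such a clause is at relative distance at least $1/24$ from every accepted input. Indeed, otherwise each of its three strings would be at distance less than $1/8$ from a line word, and the values of these line words would satisfy the clause. So at least $\beta_0Q$ tests of each violated clause fail. We may take $\beta=\gamma\beta_0$. ∎

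We now turn such a sliding system into a weakly sorted formula. Let
$$Z=\{0,\dots,\nu p-1\}^\nu,\qquad Z'=\{0,\dots,(\nu+1)p-1\}^\nu .$$
Then $|Z'|\le3|Z|$, both sets have polynomial size, and adding an offset to a point of $Z$ gives a point of $Z'$.

Call the pairs $\rho=(i,j)$ *rows*, and order the $R=NQ$ rows lexicographically. Each row gets private variables $F_\rho(z)$ and $H_\rho(z)$ for $z\in Z'$. This gives two tracks, each ordered lexicographically by $(\rho,z)$. We impose three kinds of constraints.

1. For each row $\rho$ and each $z\in Z$, test $\rho$ passes at $z$ on the tables $F_\rho,H_\rho$.
2. Take the monotone expander of Tool A.7 on the $R$ rows. For each of its maps $\psi$, each $\rho$ in the domain of $\psi$, and each $z\in Z'$, require $F_\rho(z)=F_{\psi(\rho)}(z)$.
3. Take the monotone expander on $[Q]$. For each of its maps $\psi$, each $i$, each $j$ in the domain of $\psi$, and each $z\in Z'$, require $H_{(i,j)}(z)=H_{(i,\psi(j))}(z)$.

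We write each constraint as one clause per rejected bit pattern. Clauses of the same kind, with the same sign pattern and (for kinds 2 and 3) the same map, form a group ordered by $(\rho,z)$. There are $O(1)$ groups.

Every literal position is strictly increasing along its group. For kind 1 it has the form $(\rho,z)\mapsto(\rho,z+o)$, where $o$ depends only on the row and the position. For kinds 2 and 3 it keeps $z$ and applies a strictly increasing map to the row. The formula is thus weakly $O(1)$-sorted, and it has size $O(R|Z|)$.

In the YES case, we satisfy it by copying $F$ and $H_i$ into every row $(i,j)$.

In the NO case, fix an assignment that violates $V_1,V_2,V_3$ constraints of the three kinds. For $z\in Z'$, let $F^*(z)$ be a majority value of $F_\rho(z)$ over all rows. Let $H_i^*(z)$ be a majority value of $H_{(i,j)}(z)$ over all $j$. Extend these tables arbitrarily to $\mathbb Z^\nu$.

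Fix $z$, and let $A$ be the set of rows that disagree with $F^*(z)$. Then $|A|\le R/2$, so the expander maps $A$ to at least $\lambda|A|$ rows outside $A$. Each of these gives a violated equality. The same argument applies to each $H_i^*$. Hence at most $(V_2+V_3)/\lambda$ variables differ from their majority values.

Each variable is read by at most $q$ constraints of kind 1. The majority tables fail at least $\beta R$ tests at every $z\in Z$. Therefore
$$\beta R|Z|\le V_1+q(V_2+V_3)/\lambda .$$
So every assignment violates $\Omega(R|Z|)$ clauses.

Finally, we make the tracks of each group distinct. For each group $G$ and position $l$, introduce a new track with one variable for each $\kappa\in G$, ordered as in $G$. In $\kappa$, replace $v_l(\kappa)$ by this new variable, and add two clauses stating that the two variables are equal. These clauses form two new groups for each pair $(G,l)$, each on two distinct tracks.

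The size and the numbers of tracks and groups grow by constant factors, and satisfiability is preserved. If an assignment violates an old clause, then it violates the replacement or one of the equality clauses belonging to it. This proves Lemma 9. ∎

### 3.2 Reduction to circular arcs

Let $\Phi$ be $r$-sorted, with groups $G_1,\dots,G_r$, some of which may be empty.

*An acyclic graph.* Each variable or clause $\xi$ gets a source $s(\xi)$ and a sink $t(\xi)$. For each variable $v$ and bit $b$, we create the *$b$-path*
$$s(v)\to u_{0,b}(v)\to u_{1,b}(v)\to\dots\to u_{r,b}(v)\to t(v).$$
For each literal $[v=b]$ of a clause $\kappa\in G_j$, we add the edges
$$s(\kappa)\to u_{j-1,b}(v),\qquad u_{j,b}(v)\to t(\kappa).$$
We call $u_{j-1,b}(v)\to u_{j,b}(v)$ the *link* of this literal. No two literals have the same link, since a variable occurs at most once per group.

The nodes fall into at most $M=r(2r+6)$ *families*:

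- for each track or group, its sources;
- for each track or group, its sinks;
- for each track $T$ and each $j,b$, the family $U_{T,j,b}=\{u_{j,b}(v):v\in T\}$.

Each family inherits the order of its track or group. Number the families so that the sources come first, then the families $U_{T,j,b}$ by increasing $j$, and then the sinks. Put $\Delta=1/(2M+2)$. Place the nodes of family $f$ at distinct points of $[2f\Delta,(2f+1)\Delta]$, in their order. Nodes of different families are then at distance at least $\Delta$.

*The arcs.* We create three kinds of open arcs.

- Each edge $x\to y$ gives the *edge arc* $(x,y)$.
- Each $\xi$ gives a *return arc*, which runs from $t(\xi)$ through $0$ to $s(\xi)$.
- If $\ell$ more of the above arcs start at a node $x$ than end there, we add $\ell$ copies of the *filler* $(0,x)$. If $\ell$ more end than start, we add $\ell$ copies of the filler $(x,1)$.

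Now equally many arcs start and end at each node, and consequently also at $0$. So the load has the same value $k$ at all other points, and the total length of the arcs is $k$.

There are at most $(2r+5)|\Phi|$ edge and return arcs, and so at most that many fillers start at $0$. Counting the arcs just after $0$ gives
$$|\Phi|\le k\le(2r+6)|\Phi| .$$

*Completeness.* Let $a$ satisfy $\Phi$. Route each variable $v$ along its $(1-a_v)$-path, and each clause through the link of a true literal. These paths are edge-disjoint. Each path, together with its return arc, forms a color class of total length $1$.

The unused arcs are still balanced at every node and at $0$, and none of them contains $0$. Starting at $0$, we can therefore follow unused arcs until we reach $1$, which gives another class of length $1$. We repeat this until no arc remains. All classes have length $1$, so we use exactly $k$ colors.

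*Soundness.* Suppose that there is a coloring with at most $(1+\eta)k$ colors. The lengths left uncovered by the classes add up to at most $\eta k$. Call a class *tight* if it leaves less than $\Delta$ uncovered. At most $\eta k/\Delta$ classes are not tight.

The return arcs lie in distinct classes, since they all contain $0$. Consider a tight class containing the return arc of $\xi$. Every filler intersects this arc. So the rest of the class consists of edge arcs $(x_1,y_1),\dots,(x_\ell,y_\ell)$ with
$$s(\xi)\le x_1,\qquad y_i\le x_{i+1}\ \ (1\le i<\ell),\qquad y_\ell\le t(\xi). \tag{2}$$
By tightness, the two nodes in each of these inequalities belong to the same family.

Suppose that $\xi=v$ is a variable of track $T$. Sinks have no outgoing edges. Hence the families visited between the sources and the sinks of $T$ are $U_{T,0,b},\dots,U_{T,r,b}$, for a single bit $b$. Each of the edges joins two nodes of one variable. By (2), these variables form a non-decreasing sequence lying between $v$ and $v$. So the class contains the entire $b$-path of $v$.

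Suppose that $\xi=\kappa$ is a clause of $G_j$. The first edge enters a family $U_{T,j-1,b}$, and the last edge must leave $U_{T,j,b}$. So there are exactly three edges. The tracks of $G_j$ are distinct, so the first and last edges belong to the same literal position $l$. Say that they belong to the clauses $\kappa_1$ and $\kappa_2$, and that the middle edge belongs to the variable $v$. Then (2) gives
$$\kappa\le\kappa_1,\qquad v_l(\kappa_1)\le v\le v_l(\kappa_2),\qquad\kappa_2\le\kappa .$$
Since $v_l$ is strictly increasing, $\kappa_1=\kappa_2=\kappa$. So the class contains the link of a literal of $\kappa$.

We now define an assignment. If the class of the return arc of $v$ is tight and contains the $b$-path, set $a_v=1-b$. Set the other variables arbitrarily.

Consider a clause such that its own class and the classes of all its variables are tight. Its class contains the link of one of its literals $[v=b]$. Then the class of $v$ cannot contain the $b$-path, so $a_v=b$ and the clause is satisfied.

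Each variable occurs in at most $r$ clauses. The number of violated clauses is therefore at most
$$r\cdot\frac{\eta k}{\Delta}\le\frac{\eta\,r(2r+6)}{\Delta}\,|\Phi| .$$
For $\eta=\alpha\Delta/(2r(2r+6))$ this is less than $\alpha|\Phi|$. Together with Lemma 9, we obtain the following.

**Theorem 12.** There is a constant $\eta>0$ such that, given a family of circular arcs with maximum load $k$, it is NP-hard to distinguish $\mathrm{OPT}=k$ from $\mathrm{OPT}>(1+\eta)k$. Hence Circular-Arc Coloring has no PTAS unless P = NP.

Since $k\ge|\Phi|$ can be assumed arbitrarily large, the theorem also excludes an asymptotic PTAS.

## 4 Conclusion and Open problems

We have shown that CAC has no PTAS unless P = NP, and that it admits a polynomial time $(4/3+\varepsilon)$-approximation. The exact approximation threshold between $1+\eta$ and $4/3$ remains open. Improving our algorithm would require a better treatment both of classes with four long arcs and of mixtures of pairs and triples. On the other side, it would be interesting to find a reduction with a reasonable explicit value of $\eta$.

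## References

1. A. Antoniadis, F. Hüffner, P. Lenzner, C. Moldenhauer, A. Souza. Balanced interval coloring. STACS 2011.
2. S. Arora, C. Lund, R. Motwani, M. Sudan, M. Szegedy. Proof verification and the hardness of approximation problems. *J. ACM*, 1998.
3. E. Ben-Sasson, O. Goldreich, P. Harsha, M. Sudan, S. Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. *SIAM J. Comput.*, 2006.
4. J. Bourgain, A. Yehudayoff. Expansion in $SL_2(\mathbb R)$ and monotone expanders. *Geom. Funct. Anal.*, 2013.
5. I. Dinur. The PCP theorem by gap amplification. *J. ACM*, 2007.
6. R. Duh, M. Fürer. Approximation of $k$-set cover by semi-local optimization. STOC 1997.
7. I. Dinur, O. Meir. Derandomized parallel repetition via structured PCPs. *Comput. Complexity*, 2011.
8. Z. Dvir, A. Wigderson. Monotone expanders: constructions and applications. *Theory of Computing*, 2010.
9. S. Even, A. Itai, A. Shamir. On the complexity of timetable and multicommodity flow problems. *SIAM J. Comput.*, 1976.
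10. W. Fernandez de la Vega, G. Lueker. Bin packing can be solved within $1+\varepsilon$ in linear time. *Combinatorica*, 1981.
11. M. Garey, D. Johnson, G. Miller, C. Papadimitriou. The complexity of coloring circular arcs and chords. *SIAM J. Algebraic Discrete Methods*, 1980.
12. C. Hurkens, A. Schrijver. On the size of systems of sets every $t$ of which have an SDR, with an application to the worst-case ratio of heuristics for packing problems. *SIAM J. Discrete Math.*, 1989.
13. D. Kar, A. Khan, A. Wiese. Approximation algorithms for Round-UFP and Round-SAP. arXiv:2202.03492, 2022.
14. I. Karapetian. On coloring of arc graphs. *Dokl. Akad. Nauk Armyan. SSR*, 1980.
15. A. Khan, A. Lonkar, A. Maiti, A. Sharma, A. Wiese. Tight approximation algorithms for two-dimensional guillotine strip packing. ICALP 2022.
16. V. Kumar. An approximation algorithm for circular arc colouring. *Algorithmica*, 2001.
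17. D. Marx. A short proof of the NP-completeness of circular arc coloring. Manuscript, 2003.
18. J. Orlin, M. Bonuccelli, D. Bovet. An $O(n^2)$ algorithm for coloring proper circular arc graphs. *SIAM J. Algebraic Discrete Methods*, 1981.
19. C. Papadimitriou, M. Yannakakis. Optimization, approximation, and complexity classes. *J. Comput. Syst. Sci.*, 1991.
20. W.-K. Shih, W.-L. Hsu. An approximation algorithm for coloring circular-arc graphs. SIAM Conference on Discrete Mathematics, 1990.
21. A. Tucker. Coloring a family of circular arcs. *SIAM J. Appl. Math.*, 1975.
22. M. Valencia-Pabon. Revisiting Tucker's algorithm to color circular arc graphs. *SIAM J. Comput.*, 2003.
23. J. Vygen. NP-completeness of some edge-disjoint paths problems. *Discrete Appl. Math.*, 1995.

## A Tools

**A.1 (Coloring by load [21]).** In polynomial time, intervals of maximum load $L$ can be colored with $L$ colors, and circular arcs of maximum load $L$ with $2L$ colors.

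**A.2 (Few colors [11]).** For every fixed $k$, a $k$-coloring of a family of circular arcs can be found in polynomial time if one exists.

**A.3 (Balanced splitting [1]).** Given a family of intervals and an integer $M$, one can partition the family into $M$ parts whose loads differ by at most one at every point. The running time is polynomial in $M$ and the size of the family.

**A.4 (Set packing [12]).** For families of four-element sets, the problem of finding a largest pairwise disjoint subfamily has a polynomial time $(2+\varepsilon)$-approximation. We use only the ratio $3$.

**A.5 (PCP theorem [2]).** For some $\gamma>0$, it is NP-hard to distinguish satisfiable 3-CNF formulas from those in which every assignment violates at least a $\gamma$ fraction of the clauses. Each clause may be assumed to have three distinct variables.

**A.6 (Assignment testers [5]; see also [3]).** For every $\delta>0$ there are constants $q_0$ and $\beta_0>0$ and a polynomial time algorithm with the following property. It turns a Boolean circuit into a list of constraints, each on at most $q_0$ bits taken from the inputs and from a set of auxiliary bits. Every accepted input has an extension satisfying all constraints. If an input has relative Hamming distance at least $\delta$ from all accepted inputs, then every extension violates at least a $\beta_0$ fraction of the constraints.

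**A.7 (Monotone expanders [4]).** There are constants $d_0$ and $\lambda>0$ with the following property. For every $R$, one can construct in time polynomial in $R$ strictly increasing partial maps $\psi_1,\dots,\psi_{d_0}$ from $[R]$ to $[R]$ such that
$$\Big|\bigcup_l\psi_l(A)\Big|\ge(1+\lambda)|A|\qquad\text{for all }A\subseteq[R]\text{ with }|A|\le R/2 .$$
The construction in [4] covers all sufficiently large $R$. For the finitely many smaller values, take all shifts $x\mapsto x+s$.
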